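\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}

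\title{Parallel Approximate Undirected Shortest Paths\\ in Almost-Linear Work at Every Accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized parallel algorithm that computes a $(1+\eps)$-approximate shortest path tree of an undirected graph with $n$ vertices and $m$ edges in $m^{1+o(1)}$ work and $\eps^{-1}n^{o(1)}$ depth. The work does not depend on $\eps$. The same bounds hold for uncapacitated minimum cost flow. The algorithm of Andoni, Stein and Zhong (STOC'20) needs $\tO(m/\eps^3)$ work and $\tO(1/\eps^2)$ depth for one path, and the best later algorithm, due to Grunau, Kyng and Zuzic, needs $\tO(m/\eps)$ work and $\tO(1/\eps)$ depth. Our work is optimal up to the subpolynomial factor. A polynomially better dependence of the depth on $\eps$ would beat breadth-first search for reachability in layered directed graphs.

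Our main tool is a \emph{sparse expansion} of vertex potentials that controls their cut norm and their Lipschitz norm at the same time. We use it in a barrier method that takes $\eps^{-1}n^{o(1)}$ rounds and, over all rounds together, examines an average edge only $n^{o(1)}$ times.
\end{abstract}

\section{Introduction}

Shortest paths in an undirected graph take nearly linear sequential time, and one would like a parallel algorithm that keeps this work and has small depth. For exact distances in sparse graphs, the best depth known with almost-linear work is $n^{1/2+o(1)}$~\cite{RHM23,CF23}. Approximation helps a great deal. Improving on Cohen's hopsets~\cite{Coh00}, Andoni, Stein and Zhong~\cite{ASZ20} and, independently, Li~\cite{Li20} obtained nearly linear work and polylogarithmic depth for every constant $\eps$. The bounds of~\cite{ASZ20} for a $(1+\eps)$-approximate $s$--$t$ path are $\tO(m/\eps^3)$ work and $\tO(1/\eps^2)$ depth. Rozho\v{n} et al.~\cite{RGH22} gave a deterministic algorithm with $\tO(m/\eps^2)$ work and $\tO(1/\eps^2)$ depth. Grunau, Kyng and Zuzic~\cite{GKZ25}, using the accelerated method of~\cite{AJJST22,JT23}, reached $\tO(m/\eps)$ work and $\tO(1/\eps)$ depth.

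These algorithms all solve uncapacitated minimum cost flow by a first-order method in the spirit of Sherman~\cite{She17}, and they read the whole graph in every iteration. They are therefore work-efficient only when $\eps$ is large. Dijkstra's algorithm pays nothing for accuracy, which suggests the following question.

\begin{question}
Can approximate shortest paths be computed in depth about $1/\eps$ with almost-linear work, however small $\eps$ is?
\end{question}

We show that they can.

\subsection{Our Results and Comparison to Prior Approaches}

The input is a connected undirected graph with nonnegative integer weights bounded by $\poly(n)$. Our algorithms run on a randomized PRAM and succeed with high probability.

\begin{theorem}[Parallel approximate shortest paths, restatement of Theorem~\ref{thm:sssp}]\label{thm:intro1}
Given a source $s$ and $\eps\in(0,1/2)$, we can compute a spanning tree $\mathcal T$ with $\dist_{\mathcal T}(s,v)\le(1+\eps)\dist(s,v)$ for all $v$, in $mn^{o(1)}$ work and $\eps^{-1}n^{o(1)}$ depth.
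\end{theorem}

\begin{theorem}[Parallel uncapacitated minimum cost flow, restatement of Theorem~\ref{thm:flow}]\label{thm:intro2}
Given polynomially bounded integer demands and $\eps\in(0,1/2)$, we can compute a $(1+\eps)$-approximate uncapacitated minimum cost flow, and a dual solution that certifies it, in $mn^{o(1)}$ work and $\eps^{-1}n^{o(1)}$ depth.
\end{theorem}

The factors $n^{o(1)}$ do not depend on $\eps$. For $\eps\ge1/m$ they are $2^{O(\log^{3/4}n\log\log n)}$.

\paragraph{Parallel algorithms.}
Take $\eps=n^{-c}$ with $0<c<1/2$ and a sparse graph. Earlier algorithms offer $n^{1+c+o(1)}$ work with $n^{c+o(1)}$ depth~\cite{GKZ25}, or $n^{1+o(1)}$ work with $n^{1/2+o(1)}$ depth~\cite{RHM23,CF23}. Recent directed algorithms go below depth $\sqrt n$, but only with work polynomially larger than $n$~\cite{ABPS26,HLMT26}. We obtain $n^{1+o(1)}$ work and $n^{c+o(1)}$ depth together. When $1/\eps$ is smaller than our subpolynomial factor, for instance when $\eps$ is constant, the bounds of~\cite{GKZ25} remain better, and that algorithm is deterministic.

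\paragraph{Sequential algorithms.}
Minimum cost flow can be solved exactly in $m^{1+o(1)}$ sequential time~\cite{CKL22}; see also~\cite{BCK24,KMPS26}. Those algorithms move along one cycle or one cut at a time, for $m^{1+o(1)}$ steps. Theorem~\ref{thm:intro2} keeps their work and reduces the number of steps to about $1/\eps$.

\paragraph{What we do not prove.}
Ideally the work would be $\tO(m)$ and the depth polylogarithmic for every $\eps$. We fall short in both respects, and each gap meets a well-known open problem.

First, work $\tO(m)$ for all $\eps$ in Theorem~\ref{thm:intro2} would decide the existence of a perfect bipartite matching in nearly linear time. Second, take a directed graph with layers $0,\dots,h$ and arcs from each layer to the next. A vertex of layer $h$ is reachable from a vertex of layer $0$ exactly when their undirected distance is $h$, and accuracy $\eps=1/(2h)$ decides this. So depth $\eps^{-1+c}n^{o(1)}$ in Theorem~\ref{thm:intro1} would give reachability in $m^{1+o(1)}$ work and $h^{1-c}n^{o(1)}$ depth. We know of no such algorithm for sparse graphs and polynomially large $h\le\sqrt n$.

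\subsection{Our Techniques}

\subsubsection{Sparse Expansions}

Our starting point is the $\ell_1$ interior point method of~\cite{CKL22} in its dual form~\cite{BCK24}. It keeps a vertex potential with positive slack on every edge, and it updates an edge only when the slack has changed noticeably. The number of updates is governed by the $\ell_1$ norm of the relative changes, which is a cut norm.

Suppose every slack stays above an $\eps$ fraction of the edge weight. Then it is safe to move an $\eps$ fraction of the way to the optimum in one step, so about $1/\eps$ steps should suffice. Such a step consists of many cuts, and they must not pile up on any edge. We therefore need steps that are small in a cut norm and in a Lipschitz norm simultaneously.

We write potentials as combinations of \emph{atoms} of bounded overlap, in a way that respects both norms. The coefficient of each atom is computed by a small graph, its \emph{gadget}, so the construction can be applied again to any collection of gadgets. The key step is to pass through logarithmically many metrics that interpolate between the two norms and to telescope over them. The resulting sum can be written in two ways, one for each norm.

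Several ingredients are borrowed. We choose metrics by multiplicative weights and recurse on one random choice, as in the cut decompositions of R\"acke~\cite{Rac08} and M\k{a}dry~\cite{Mad10}. We project edges to nearby terminals as in the subemulators of~\cite{ASZ20}, with terminals chosen as by Thorup and Zwick~\cite{TZ01}; this combination also appears in~\cite{KMP24,KMPS26}. We smooth the projection by a partition of unity in the style of Lee and Naor~\cite{LN05}, built from exponential shifts~\cite{MPVX15}. Length-constrained flow shortcuts~\cite{HHL24,HJL25} also capture length and congestion together, on the side of flows. We do not use them, because we need a sparse linear map on potentials.

\subsubsection{Minimum Cost Flow and Shortest Paths}

In each round we move all atoms that have a large gradient, and we find the edges that need an update by sampling. When edges are updated, we collect the gadgets of the atoms that touch them and expand this small graph again. As in~\cite{CKL22,BCK24}, the expansions form a hierarchy whose higher levels are smaller and are rebuilt more often. Our rebuilding times are random and memoryless, so that stale edge data does no more harm on average than current data.

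An expansion is good only in expectation, and only for a potential fixed in advance. The direction from the current point to the optimum is not fixed. We compete instead with the direction from the \emph{starting} point to the optimum, and in every round we pull the iterate slightly back toward the start. This reduces the optimality gap by a constant factor. Repeating it minimizes the barrier to high precision, which yields an acyclic flow. Random choices of incoming edges, as in~\cite{BFKL21}, then give a tree.

\section{Preliminaries}

Throughout, $n$ is the number of vertices of the input graph, $\tO$ hides powers of $\log n$, and $\chi$ stands for a factor $2^{O(\log^{3/4}n\log\log n)}$. We contract the edges of weight $0$ and restore them along a spanning forest at the end, so $w_e\ge1$. We count arithmetic on reals at unit cost. We use standard parallel routines for sorting, prefix sums, connectivity, trees, and batched operations on search trees.

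An event holds \emph{w.h.p.} if it fails with probability at most $n^{-c}$, for a constant $c$ of our choice. Some of our steps can fail with such a probability. We always analyze the ideal process in which a failed step is repaired; it coincides with the real process w.h.p.

A \emph{potential} $f$ is a real function on the nodes of a graph. Its \emph{tension} on an oriented edge $e$ from $v$ to $v'$ is $f(e)=f(v')-f(v)$. Each input edge gives two arcs. A flow $F$ is a nonnegative function on the arcs, with cost $w(F)=\sum_e w_eF_e$ and net inflow $b^F_v$ at $v$. For a demand $b\ne0$ with $\sum_v b_v=0$, let $\OPT$ be the least cost of a flow with $b^F=b$. A potential $\varphi$ is \emph{feasible} if $\varphi(e)\le w_e$ on every arc. By duality, $\OPT$ is the maximum of $\ip b\varphi$ over feasible $\varphi$.

A \emph{network} is a multigraph with arbitrarily oriented edges, each having a capacity $u_e>0$ and a length $\ell_e>0$. For a set $\Gamma$ of edges put
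\[
\cost_\Gamma(f)=\sum_{e\in\Gamma}u_e|f(e)|,\qquad \lip_\Gamma(f)=\max_{e\in\Gamma}|f(e)|/\ell_e .
\]
Our networks have $\poly(n)$ edges, and their capacities and lengths lie in $2^{\pm O(\log^3n)}$. We check the latter at the end of Section~\ref{sec:exp}.

We use the following two results.

\begin{theorem}[\cite{RGH22}]\label{thm:const}
In $\tO(m)$ work and $\tO(1)$ depth one can approximate $\OPT$, and all distances from a given source, from above within a factor $2$.
\end{theorem}

\begin{theorem}[\cite{CMPS25}]\label{thm:expander}
Given an unweighted graph with $N$ edges and $\phi\in(0,1)$, one can w.h.p. partition its vertices into sets that induce subgraphs of conductance at least $\phi$, with $\tO(\phi N)$ edges between different sets, in $\tO(N/\phi^2)$ work and $\tO(1/\phi^4)$ depth.
\end{theorem}

\section{Sparse Expansions}\label{sec:exp}

\begin{definition}[Sparse expansion]
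An \emph{expansion of quality $\beta$} of a network $G$ is a random family of \emph{atoms}. An atom $\alpha$ consists of a potential $\theta_\alpha$ on $G$ with some nonzero tension, a network $\Gamma_\alpha$ called its \emph{gadget}, and a linear function $z_\alpha(f)$ of the tensions of $f$ on $\Gamma_\alpha$. Gadgets use nodes of $G$ and new nodes. They may share nodes but not edges. We require the following, where in (X1) and (X2) $f$ is any potential on all these nodes.
\begin{enumerate}
\item[(X1)] $f(e)=\sum_\alpha z_\alpha(f)\theta_\alpha(e)$ for every edge $e$ of $G$.
\item[(X2)] $|z_\alpha(f)|\cost_G(\theta_\alpha)\le\cost_{\Gamma_\alpha}(f)$ and $|z_\alpha(f)|\lip_G(\theta_\alpha)\le\lip_{\Gamma_\alpha}(f)$.
\item[(X3)] Each edge of $G$ has nonzero tension in at most $\beta$ atoms. Each gadget has at most $\beta$ edges.
\item[(X4)] Every fixed potential $f$ on $G$ has an extension to the new nodes, depending on the random family, with $\max_\alpha\lip_{\Gamma_\alpha}(f)\le\beta\lip_G(f)$ and $\E\sum_\alpha\cost_{\Gamma_\alpha}(f)\le\beta\cost_G(f)$.
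\end{enumerate}
\end{definition}

\begin{theorem}[Construction of an expansion]\label{thm:exp}
There is $\beta=2^{O(\sqrt{\log n}\log\log n)}$ such that an expansion of quality $\beta$ of any network with $N$ edges can be drawn in $N\beta$ work and $\beta$ depth.
\end{theorem}

Put $k=2^{\lceil\sqrt{\log n}\rceil}$, and note that $\poly(k)$ absorbs powers of $\log n$. We shrink the network by a factor of about $k$ at a time. Losses that multiply across these steps must be $\tO(1)$, while the other losses may be $\poly(k)$.

In Lemmas~\ref{lem:term}, \ref{lem:local} and~\ref{lem:lift}, $G$ is a connected network with $N$ edges and maximum degree $3$. The constructions in these lemmas take $N\poly(k)$ work and $\poly(k)$ depth.

\subsection{Terminals and Local Atoms}

Given edge weights in $(0,\infty]$ with distance function $d$, and a set $T$ of \emph{terminals}, the \emph{bunch} of $v$ is $B(v)=\{v':d(v,v')<d(v,T)\}$.

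\begin{lemma}[Small bunches, after \cite{TZ01}]\label{lem:term}
For any edge weights we can find a nonempty set of $O(1+N/k)$ nodes such that, for every superset $T$, each bunch has $\poly(k)$ nodes and each node lies in $\poly(k)$ bunches.
\end{lemma}
\begin{proof}
If $N<k^2$, any single node will do. Otherwise sample each node with probability $1/k$. W.h.p. we get $\Theta(N/k)$ nodes, and all bunches have fewer than $r=\Theta(k\log n)$ nodes. Truncated Dijkstra searches find the bunches. Now add the $O(N/k)$ nodes that lie in more than $rk$ bunches. Adding terminals only shrinks bunches.
\end{proof}

A \emph{local path from $v$} is a fixed shortest path from $v$ to a node of $B(v)$ or to a fixed nearest terminal. All its nodes, except possibly the last, lie in $B(v)$. Since degrees are bounded, a local path has $\poly(k)$ edges, and every node or edge lies on $\poly(k)$ local paths.

\begin{lemma}[Local atoms]\label{lem:local}
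We can find a nonempty set $T_0$ of $\tO(1+N/k)$ nodes, a single node if $N<k^2$, and a family of triples $(C_\alpha,P_\alpha,z'_\alpha)$. Here $C_\alpha$ is a set of nodes, $P_\alpha$ is a set of $\poly(k)$ edges, and $z'_\alpha$ is a linear function of the tensions on $P_\alpha$. Each node lies in $\tO(1)$ sets $C_\alpha$, and each edge lies in $\poly(k)$ sets $P_\alpha$. Every potential $\psi$ that vanishes on $T_0$ satisfies $\psi=\sum_\alpha z'_\alpha(\psi)\one_{C_\alpha}$ and
\[
|z'_\alpha(\psi)|\cost_G(\one_{C_\alpha})\le\poly(k)\cost_{P_\alpha}(\psi),\qquad
|z'_\alpha(\psi)|\lip_G(\one_{C_\alpha})\le\poly(k)\lip_{P_\alpha}(\psi).
\]
\end{lemma}
\begin{proof}
For $0\le i,j\le I$ put $h_i=2^{i-1}\ell_{\min}$ and $c_j=2^{1-j}u_{\max}$, where $I=\tO(1)$ is such that $h_I\ge\ell_{\max}$ and $c_I\le u_{\min}$. For a grid point $g=(i,j)$, let $G_g$ consist of the edges with $\ell_e\le h_i$ or $u_e\ge c_j$. These graphs grow with $i$ and $j$. The graph $G_{(0,0)}$ has no edges, and $G_g=G$ if $i=I$ or $j=I$.

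For each $g$ apply Lemma~\ref{lem:term} with weight $1$ on $G_g$ and $\infty$ elsewhere, and let $T_0$ be the union of the results. If $N<k^2$, use the same node each time. Call a component of $G_g$ \emph{free} if it avoids $T_0$. A free component is a bunch, so it has $\poly(k)$ nodes. Fix a representative node in each free component. Let $\psi_g(v)$ be the value of $\psi$ at the representative of the component of $v$ in $G_g$, or $0$ if that component is not free.

Consider a grid step from $g$ to $g'=(i',j')$, which increases one coordinate by $1$, and a node $v$. If the component of $v$ in $G_g$ is free, take the local path in $G_{g'}$ from its representative to the representative of its component in $G_{g'}$, or to the nearest terminal if the latter component is not free. Otherwise take the empty path. The drop of $\psi$ along this path is $\psi_g(v)-\psi_{g'}(v)$. Write it as $\cl_v(g,g')+\ex_v(g,g')$, where $\cl$ collects the edges with $\ell_e\le h_{i'}$ and $\ex$ collects the other edges, all of which have $u_e\ge c_{j'}$.

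For $g=(i,j)$ with $i,j<I$, put $g_1=(i+1,j)$, $g_2=(i,j+1)$, $g_3=(i+1,j+1)$, and
\[
z_g(v)=\cl_v(g,g_1)+\cl_v(g_1,g_3)-\cl_v(g,g_2)-\cl_v(g_2,g_3).
\]
This number depends only on the component $C$ of $v$ in $G_g$, and it is $0$ unless $C$ is free. For each free $C$ we create a triple with $C_\alpha=C$ and $z'_\alpha=z_g(v)$, where $P_\alpha$ is the union of the four paths. Each path is local and serves $\poly(k)$ triples, so the counting claims hold.

In $\sum_g z_g(v)$ all steps in the interior of the grid cancel. On the sides $i=I$ and $j=I$ the paths are empty, and on the side $i=0$ we have $\cl=0$. On the side $j=0$ we have $\ex=0$, so this side contributes $\psi_{(0,0)}(v)-\psi_{(I,0)}(v)=\psi(v)$. This proves the formula for $\psi$.

The edges leaving $C$ have $\ell_e>h_i$ and $u_e<c_j$. Hence $\lip_G(\one_C)\le1/h_i$ and $\cost_G(\one_C)\le3|C|c_j$. By definition, $|z'_\alpha(\psi)|\le\poly(k)h_i\lip_{P_\alpha}(\psi)$. The drops around a square sum to zero, so $z'_\alpha(\psi)$ also equals minus the same expression in $\ex$. This gives $|z'_\alpha(\psi)|\le O(1/c_j)\cost_{P_\alpha}(\psi)$.
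\end{proof}

\subsection{Replacing Links by Stars}

A \emph{link} $\lambda$ joins two distinct nodes $a,a'$ of a set $T$. It has a \emph{dead zone} $D_\lambda\ge0$ and a \emph{price} $c_\lambda\in(0,\infty]$, with $D_\lambda>0$ if $c_\lambda=\infty$. Finite nonzero values lie in $2^{\pm\tO(1)}$. With the convention $\infty\cdot0=0$, the \emph{excess} of a potential on $T$ is
\[
\Ex(f)=\sum_\lambda c_\lambda\big(|f(a)-f(a')|-D_\lambda\big)^+ .
\]

\begin{lemma}[Stars]\label{lem:star}
In nearly linear work and $\tO(1)$ depth we can build a network $H$ with $\tO(|T|)$ edges on $T$ and new nodes, in which capacity $0$ and length $\infty$ are allowed. Each link gets a path $P_\lambda$ of at most four edges of $H$ between its ends, and a splitting $f(a)-f(a')=\cl_\lambda(f)+\ex_\lambda(f)$ into linear functions of the tensions on $P_\lambda$. The following hold.
\begin{enumerate}
\item[(a)] $|\cl_\lambda(f)|\le\tO(D_\lambda)\lip_{P_\lambda}(f)$, \ $c_\lambda|\ex_\lambda(f)|\le\cost_{P_\lambda}(f)$, \ and $\sum_\lambda c_\lambda|\ex_\lambda(f)|\le\cost_H(f)$. In particular $\cl_\lambda=0$ if $D_\lambda=0$, and $\ex_\lambda=0$ if $c_\lambda=\infty$.
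\item[(b)] All links whose paths use a given edge have a common end.
\item[(c)] Every $f$ on $T$ of finite excess has an extension with values in $[\min f,\max f]$ such that $\lip_H(f)\le1$ and $\cost_H(f)\le\tO(\Ex(f))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Round the positive dead zones up to powers of $2$. Merge links with the same ends and the same dead zone, adding their prices. Then round the finite prices up to powers of $2$. The excess at most doubles. The links now form $\tO(1)$ simple graphs, one for each pair $(D,c)$. By $O(\log n)$ applications of Theorem~\ref{thm:expander}, we partition the edges of each graph into subgraphs $X$ of conductance $1/\tO(1)$, with every node in $O(\log n)$ of them.

By Cheeger's inequality there is $\tau=\tO(1)$ such that a lazy random walk of $\tau$ steps in $X$, from any start, ends at $a'$ with probability at least $\deg(a')/(2\vol X)$. Give $X$ a new center $o$. For each node $a$ of $X$ add a node $\hat a$, an edge $a\hat a$ of capacity $c\deg(a)$ and length $\infty$, and an edge $\hat ao$ of capacity $0$ and length $\tau D$. If $D=0$, identify $\hat a$ with $o$. If $c=\infty$, identify $\hat a$ with $a$. A link of $X$ gets the path $a,\hat a,o,\hat a',a'$, with $\cl_\lambda(f)=f(\hat a)-f(\hat a')$. Then (a) and (b) are immediate.

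For (c), start the walk from its stationary distribution. Each step crosses a given edge with probability $1/\vol X$. By the triangle inequality,
\[
\sum_{a,a'}\frac{\deg(a)\deg(a')}{2(\vol X)^2}\big(|f(a)-f(a')|-\tau D\big)^+\le\frac{\tau}{\vol X}\sum_{e\in X}\big(|f(e)|-D\big)^+ .
\]
So for some $a'$ we have $\sum_a\deg(a)(|f(a)-f(a')|-\tau D)^+\le2\tau\sum_{e\in X}(|f(e)|-D)^+$. Put $f(o)=f(a')$, and let $f(\hat a)$ be the point nearest to $f(a)$ within distance $\tau D$ of $f(o)$. If $c=\infty$, the right side above is $0$, so $f(\hat a)=f(a)$ as required.
\end{proof}

\subsection{Lifting from a Smaller Network}

\begin{lemma}[Lift]\label{lem:lift}
Let $N\ge k^2$, and let $T_0$ be a set of $\tO(N/k)$ nodes. We can draw a connected network $H$ with $\tO(N/k)$ edges, which shares with $G$ a set $T\supseteq T_0$ of nodes, and a linear map $M$ from potentials on $H$ to potentials on $G$, with the following properties.
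\begin{enumerate}
\item[(a)] $M$ preserves constants, $Mf=f$ on $T$, and each value $Mf(v)$ depends on $\tO(1)$ values of $f$.
\item[(b)] $\cost_G(Mf)\le\cost_H(f)$. Each edge $e$ of $G$ has a set $\Gamma_e$ of $\tO(1)$ edges of $H$ with $u_e|Mf(e)|\le\cost_{\Gamma_e}(f)$ and $|Mf(e)|\le\ell_e\lip_{\Gamma_e}(f)$. Each edge of $H$ lies in $\poly(k)$ of these sets.
\item[(c)] Every fixed $f$ on $G$ extends from $T$ to $H$ with $\lip_H(f)\le\tO(\lip_G(f))$ and $\E\cost_H(f)\le\tO(\cost_G(f))$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first carry out the construction for a given probability distribution $\pi$ on the edges, and choose $\pi$ afterwards.

\emph{Metrics and terminals.} Put $y_e=(1+N\pi_e)/u_e$, so that $u_ey_e\ge1$ and $\sum_e u_ey_e=2N$. Call $e$ \emph{heavy} if $u_ey_e>k$, and \emph{light} otherwise. There are at most $2N/k$ heavy edges. Let $\mu_j=2^{j-1}\min_e\ell_e/y_e$ and
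\[
\rho_j(e)=\min(\ell_e,\mu_jy_e),\qquad 0\le j\le J,
\]
where $J=\tO(1)$ is the least index with $\rho_J=\ell$. Call $e$ \emph{$j$-paid} if $\mu_jy_e<\ell_e$. All edges are $0$-paid and none is $J$-paid. Let $d_j$ be the distance under $\rho_j$, so $d_j\le d_{j+1}\le2d_j$. Let $T$ consist of $T_0$, the ends of the heavy edges, and the sets of Lemma~\ref{lem:term} for $\rho_0,\dots,\rho_J$. For $e=vv'$ put
\[
R_j(e)=d_j(v,T)+d_j(v',T)+\rho_j(e).
\]

\begin{claim}[Partitions of unity]\label{cl:W}
For each $j$ and $v$ we can find a probability distribution $W^j_v$ on $O(\log n)$ terminals, concentrated on $v$ if $v\in T$. Each terminal in its support is reached from $v\notin T$ by two consecutive local paths of total $\rho_j$-length at most $2d_j(v,T)$. For every edge $e=vv'$,
\[
\|W^j_v-W^j_{v'}\|_1\le\tO\big(\rho_j(e)/R_j(e)\big).
\]
\end{claim}
\begin{proof}
Give each node $o$ an independent exponential shift $\xi_o$ of mean $\Delta=1/(C\log n)$, for a large constant $C$. W.h.p. all shifts are at most $1/8$. For $v\notin T$, let the score of $o$ be $d_j(v,o)/d_j(v,T)-\xi_o$. Give $o$ the weight $(1-x/\Delta)^+$, where $x$ is its score minus the least score. The score of $v$ itself is at most $0$, so a node of positive weight has $d_j(v,o)\le d_j(v,T)/4$. By memorylessness, more than $i$ nodes have positive weight with probability at most $(1-1/e)^i$, as in~\cite{MPVX15}. So w.h.p. there are $O(\log n)$ such nodes. Normalize the weights, whose sum is at least $1$, and move the weight of each $o$ to its nearest terminal. This defines $W^j_v$, and the path through $o$ has length at most $\frac32d_j(v,T)$.

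The last assertion is trivial if $\rho_j(e)\ge R_j(e)/20$. Otherwise $d_j(v,T)$ and $d_j(v',T)$ are at least $R_j(e)/3$ and differ by at most $\rho_j(e)$. For a node that has positive weight at $v$ or at $v'$, the two scores then differ by $O(\rho_j(e)/R_j(e))$. The same follows for the least scores, so each of the $O(\log n)$ relevant weights changes by $\tO(\rho_j(e)/R_j(e))$.
\end{proof}

\emph{Links.} For a light edge $e$, let $A_j(e)$ be the union of the supports of $W^j$ and $W^{j+1}$ at the two ends of $e$ (only $W^J$ if $j=J$). It has $O(\log n)$ elements. The paths of Claim~\ref{cl:W}, together with $e$ if needed, join any two terminals of $A_j(e)$ by a walk of $\rho_j$-length at most $8R_j(e)$. Each such walk has $\poly(k)$ edges. Because the walks are made of local paths, each edge of $G$ lies on $\poly(k)$ of them, and each terminal lies in $\poly(k)$ of the sets $A_j(e)$.

For each $j$ and each ordered pair of distinct terminals $a,a'$ that lie in a common $A_j(e)$, create a link of \emph{class $j$}. Its walk is the $\rho_j$-shortest of the above walks for this pair, and its dead zone is the $\rho_j$-length of that walk. Its price is $\infty$ if $j=J$, and otherwise
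\[
c^j_{aa'}=\sum_{e:\ a,a'\in A_j(e)}u_e\,\rho_j(e)/R_j(e).
\]
For every link of class $0$ add a twin with the same walk and price and with dead zone $0$. Let $H$ be the network of Lemma~\ref{lem:star} for all these links, together with copies of the heavy edges. It has $\tO(N/k)$ edges, and it is connected because $G$ is. Write $\cl^j_{aa'}$ and $\ex^j_{aa'}$ for the splitting of the link of class $j$ (not the twin), and let both be $0$ if $a=a'$.

\emph{The map.} Write $W^j_vf=\sum_aW^j_v(a)f(a)$, and define
\begin{align}
Mf(v)&=W^J_vf-\sum_{j<J}\sum_{a,a'}W^{j+1}_v(a)W^j_v(a')\cl^j_{aa'}(f)\label{eq:M1}\\
&=W^0_vf+\sum_{j<J}\sum_{a,a'}W^{j+1}_v(a)W^j_v(a')\ex^j_{aa'}(f).\label{eq:M2}
\end{align}
The two expressions agree because $\sum_{a,a'}W^{j+1}_v(a)W^j_v(a')(f(a)-f(a'))=W^{j+1}_vf-W^j_vf$. Property (a) is clear.

For a heavy edge $e$, let $\Gamma_e$ be its copy. For a light edge, let $\Gamma_e$ be the union of the paths $P_\lambda$ of the links of class $j$ inside $A_j(e)$, over all $j$ and including twins. By Lemma~\ref{lem:star}(b), each edge of $H$ lies in $\poly(k)$ of these sets.

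Across a light edge $e$, the product distribution $W^{j+1}\otimes W^j$ changes by $\tO(\rho_j(e)/R_j(e))$ in $\ell_1$. In~\eqref{eq:M1}, the relevant values of $\cl^j$ are at most $\tO(R_j(e))\lip_{\Gamma_e}(f)$ in absolute value. For $j=J$ the same holds for the differences $f(a)-f(a')=\cl^J_{aa'}(f)$. Hence
\[
|Mf(e)|\le\sum_j\tO(\rho_j(e))\lip_{\Gamma_e}(f)\le\tO(\ell_e)\lip_{\Gamma_e}(f).
\]
In~\eqref{eq:M2}, the differences $f(a)-f(a')$ arising from the first term are the values of $\ex$ on twins. Hence
\[
u_e|Mf(e)|\le\tO(1)\sum_{j<J}\frac{u_e\rho_j(e)}{R_j(e)}\sum_{\lambda\text{ of class $j$ inside }A_j(e)}|\ex_\lambda(f)| .
\]
By the choice of prices and Lemma~\ref{lem:star}(a), this is $\tO(\cost_{\Gamma_e}(f))$, and its sum over $e$ is $\tO(\cost_H(f))$. So (b) holds up to factors $\tO(1)$.

\emph{Loads.} Let $\load(e')$ be the sum, over all $j$, of the prices of the links of class $j$ whose walks use $e'$ as a $j$-paid edge, counted with multiplicity. Add $u_{e'}$ if $e'$ is heavy.

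Suppose $\lip_G(f)\le1$. On an edge $e'$ that is not $j$-paid, $|f(e')|\le\ell_{e'}=\rho_j(e')$. So a link of class $j$ exceeds its dead zone by at most the sum of $|f(e')|$ over the paid edges of its walk. This also holds for twins, since all edges are $0$-paid. In particular, links of class $J$ do not exceed their dead zones. Lemma~\ref{lem:star}(c) now gives an extension with
\begin{equation}\label{eq:load}
\lip_H(f)\le1,\qquad \cost_H(f)\le\tO(1)\sum_{e'}\load(e')|f(e')| .
\end{equation}

If $e$ contributes to the price of a link of class $j$, then the paid edges $e'$ on the walk of that link satisfy $\sum\mu_jy_{e'}\le8R_j(e)$. Also $\rho_j(e)\le\mu_jy_e$. So the contribution $u_e\rho_j(e)/R_j(e)$ is at most $8u_ey_e/\sum y_{e'}$. This has two consequences. First, summing over all contributions,
\[
\sum_{e'}\load(e')y_{e'}\le\tO\Big(\sum_eu_ey_e\Big)=\tO(N),\qquad\text{so}\qquad\sum_{e'}\pi_{e'}\frac{\load(e')}{u_{e'}}\le\tO(1).
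\]
Second, a single contribution to $\load(e')$ is at most $8k/y_{e'}\le8ku_{e'}$, and there are $\poly(k)$ of them. So $\load(e')\le\Omega u_{e'}$ for some $\Omega=\poly(k)$.

\emph{Choice of $\pi$.} Repeat the construction $r=\lceil\Omega\ln N\rceil$ times. Each time, take $\pi_e$ proportional to the exponential of the sum of the earlier values of $\load(e)/(\Omega u_e)$. The normalizing sum starts at $N$ and grows by a factor at most $1+\tO(1)/\Omega$ each time. Hence every edge has average load $\tO(u_e)$ over the $r$ constructions. We output one of them uniformly at random. Then~\eqref{eq:load} and scaling give (c).

Finally, raise every capacity of $H$ to at least $u_{\min}/|E(H)|$, and lower every length to at most $N\ell_{\max}$. This preserves (b). It preserves (c) because every tension of the extension is at most
\[
\max f-\min f\le\min\big(\cost_G(f)/u_{\min},\ N\ell_{\max}\lip_G(f)\big).
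\]
Then multiply the capacities and divide the lengths by $\tO(1)$, to obtain (b) as stated.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exp}}

We treat components separately and discard loops. To \emph{split} a network, replace each node $v$ of degree $D>3$ by a path of $D$ nodes starting at $v$, each of which receives one edge of $v$. The path edges get the total capacity at $v$, and the least length at $v$ divided by $D$. Then divide all lengths by $3$. Restricting a potential to the old nodes increases neither $\cost$ nor $\lip$. Extending it by constants along the paths preserves $\cost$ and triples $\lip$.

Let $H_0=G$, and let $G_i$ be the split of $H_i$. Apply Lemma~\ref{lem:local} to $G_i$. If $G_i$ has at least $k^2$ edges, apply Lemma~\ref{lem:lift} with the resulting $T_0$ to get $H_{i+1}$ and $M_i$. Otherwise let $H_{i+1}$ be the single node of $T_0$, let $M_i$ extend by a constant, and stop. There are $d=O(\sqrt{\log n})$ steps.

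For a potential $f$ on all these networks, $\psi_i=f|_{G_i}-M_i(f|_{H_{i+1}})$ vanishes on the set $T_0$ of step $i$. Unrolling this, with restrictions understood, $f|_G$ equals $\sum_iM_0\cdots M_{i-1}\psi_i$ plus a constant. For each triple $\alpha$ of step $i$ put
\[
\theta_\alpha=M_0\cdots M_{i-1}\one_{C_\alpha},\qquad z_\alpha(f)=z'_\alpha(\psi_i),
\]
and discard $\alpha$ if $\theta_\alpha$ is constant. This gives (X1).

The gadget $\Gamma_\alpha$ consists of copies of $P_\alpha$ and of the sets $\Gamma_e$ for $e\in P_\alpha$, with capacities multiplied and lengths divided by $\poly(k)$. Lifts and restrictions increase neither norm, so Lemmas~\ref{lem:local} and~\ref{lem:lift}(b) give (X2). The value at a node of $G$ depends on $(\log n)^{O(d)}$ nodes of each $G_i$, which gives (X3). For (X4), extend $f$ step by step. Each step multiplies $\lip$ and the expected $\cost$ by $\tO(1)$, and each edge is copied into $\poly(k)$ gadgets. Thus $\beta=\poly(k)(\log n)^{O(d)}$ bounds the quality, the depth, and the work per edge. \qed

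\medskip
It remains to check the ranges of the numbers. One step, including the scaling of gadgets, widens the range of the capacities by a factor $\poly(n)$. It widens the range of the lengths by a factor $\poly(n)u_{\max}/u_{\min}$, since a positive dead zone is at least $\mu_0\min_ey_e$. We will start from numbers in $n^{\pm O(1)}$ and nest $O(\log n)$ steps in all. So capacities stay in $2^{\pm O(\log^2n)}$ and lengths stay in $2^{\pm O(\log^3n)}$.

\section{Uncapacitated Minimum Cost Flow}

In this section $m$ denotes the number of arcs, and $V$ is the vertex set of the input graph.

\subsection{Maintaining Atoms}\label{sec:dyn}

Suppose each arc $e$ carries a \emph{spring}: a network that is a path of $O(\log n)$ edges between the ends of $e$, with private inner nodes and with capacities and lengths in $n^{\pm O(1)}$. Time runs in rounds $t=1,\dots,t_{\max}$, where $t_{\max}\le\poly(n)$. At the end of each round a user, who may act on everything seen so far, replaces some springs. We write $\cost$ and $\lip$ for the norms on the union of the current springs, and $\cost_e$ for the cost on the spring of $e$.

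\begin{lemma}[Dynamic atoms]\label{lem:dyn}
There are a number $q\le\chi$, depending only on $n$, and a data structure that offers in each round a set of \emph{live} atoms. Each has a potential $\Theta_\alpha$ on the springs and numbers $c_\alpha,r_\alpha>0$, and the following hold.
\begin{enumerate}
\item[(A1)] $\lip(\sum_\alpha y_\alpha\Theta_\alpha)\le q\max_\alpha|y_\alpha|/r_\alpha$ for all $y$. At most $q$ live atoms have a nonzero tension on any one spring.
\item[(A2)] Given $\alpha$, we can draw a random arc that equals $e$ with probability at least $\cost_e(\Theta_\alpha)/c_\alpha$. In particular $\cost(\Theta_\alpha)\le c_\alpha$.
\item[(A3)] Fix a potential $f$ on $V$ in advance. Suppose that in each round $t$ it extends to the current springs with $\lip(f)\le1$ and $\cost(f)\le X_t$, where $X_t$ is determined before round $t$. Then in each round $f=\sum_\alpha z_\alpha\Theta_\alpha$ on $V$, up to a constant, with $|z_\alpha|\le qr_\alpha$. Moreover the numbers $Y_t=\sum_\alpha c_\alpha|z_\alpha|$ satisfy $\E\sum_tY_t\le q\E\sum_tX_t$.
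\end{enumerate}
The structure also stores a potential $\Xi$, a linear function $\ip{\tilde g}f=\sum_e\tilde g_ef(e)$ of the arc tensions, and a threshold $\gamma$. In batches of depth $\chi$ it can add multiples of live atoms to $\Xi$, read tensions of $\Xi$, change numbers $\tilde g_e$, draw arcs, and list the live atoms with $|\ip{\tilde g}{\Theta_\alpha}|\ge\gamma c_\alpha$. Its own depth is $\chi$ per round. The expected total work is $\chi$ times the sum of $m+t_{\max}$ and the sizes of all replacements, requests and answers.
\end{lemma}
\begin{proof}
There are levels $0,\dots,L$, where $L=\lceil\log^{1/4}n\rceil$. Let $B=\lceil t_{\max}^{1/L}\rceil\le\chi$. At the start of round $t$ draw a fresh uniform number in $[0,1]$, and rebuild, in increasing order, every level $i$ for which this number is at most
\[
p_i(t)=\min(1,2B^i/t).
\]
The rebuilt levels form a final segment. It always includes level $L$, and it includes all levels when $t=1$.

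\emph{Levels.} Level $i$ has a set $S_i$ of springs, a network $N_i$, an expansion $\mathcal A_i$ of $N_i$ from Theorem~\ref{thm:exp}, and a set $\mathcal L_i$ of atoms. For $\alpha\in\mathcal A_i$ put $c_\alpha=\cost_{N_i}(\theta_\alpha)$ and $r_\alpha=1/\lip_{N_i}(\theta_\alpha)$. At level $0$, both $S_0$ and $N_0$ consist of copies of all current springs, $\mathcal L_0=\mathcal A_0$, and $\Theta_\alpha=\theta_\alpha$.

To build level $i\ge1$, let $S_i$ consist of fresh copies of the current springs of those arcs whose springs were replaced since level $i-1$ was built. Let $\mathcal R_i$ be the set of $\alpha\in\mathcal L_{i-1}$ with $\Theta_\alpha(e)\ne0$ for one of these arcs. Put
\[
N_i=S_i\cup\bigcup_{\alpha\in\mathcal R_i}\Gamma_\alpha,\qquad\mathcal L_i=(\mathcal L_{i-1}\setminus\mathcal R_i)\cup\mathcal A_i .
\]
For $\alpha'\in\mathcal A_i$ define, on $S_0\cup\dots\cup S_{i-1}$,
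\begin{equation}\label{eq:subst}
\Theta_{\alpha'}=\sum_{\alpha\in\mathcal R_i}z_\alpha(\theta_{\alpha'})\Theta_\alpha .
\end{equation}
On $S_i$, give $\Theta_{\alpha'}$ the tensions of $\theta_{\alpha'}$, and give the atoms of $\mathcal L_{i-1}\setminus\mathcal R_i$ tension $0$. The live atoms are those of $\mathcal L_L$. The current spring of an arc is its copy in the highest $S_i$ that contains one.

By induction on $i$, every potential $f$ on the nodes of levels $0,\dots,i$ satisfies
\begin{equation}\label{eq:id}
f(e)=\sum_{\alpha\in\mathcal L_i}z_\alpha(f)\Theta_\alpha(e)\qquad\text{for every arc }e .
\end{equation}
Indeed, for $\alpha\in\mathcal R_i$ we have $\Gamma_\alpha\subseteq N_i$, so (X1) gives $z_\alpha(f)=\sum_{\alpha'}z_{\alpha'}(f)z_\alpha(\theta_{\alpha'})$. Now apply~\eqref{eq:id} at level $i-1$ to $\theta_{\alpha'}$, extended by zero. For an arc $e$ of $S_i$, only atoms of $\mathcal R_i$ contribute, so $\theta_{\alpha'}(e)=\Theta_{\alpha'}(e)$. Thus the tensions assigned on $S_i$ are consistent with~\eqref{eq:subst}.

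\emph{Proof of (A1).} Suppose $|y_\alpha|\le r_\alpha$ on $\mathcal L_i$. By (X3), $\theta=\sum_{\alpha'\in\mathcal A_i}y_{\alpha'}\theta_{\alpha'}$ has $\lip_{N_i}(\theta)\le\beta$. By (X2), $|z_\alpha(\theta)|\le\beta r_\alpha$ for $\alpha\in\mathcal R_i$. Induction gives $\lip(\sum y_\alpha\Theta_\alpha)\le\beta^{i+1}$ on $S_0\cup\dots\cup S_i$.

By (X3), each $\alpha\in\mathcal R_i$ occurs in~\eqref{eq:subst} for at most $\beta^2$ atoms $\alpha'$. So at most $\beta^{O(L)}$ atoms, live or not, touch any one spring, and their tensions can be computed level by level. We take $q=\beta^{O(L)}\le\chi$ large enough.

\emph{Proof of (A2).} For $\alpha'\in\mathcal A_i$, choose an edge $a$ of $N_i$ with probability $u_a|\theta_{\alpha'}(a)|/c_{\alpha'}$. If $a$ lies in a spring, output its arc. If $a$ lies in $\Gamma_\alpha$, continue from $\alpha$. By (X2), we continue from $\alpha$ with probability at least $c_\alpha|z_\alpha(\theta_{\alpha'})|/c_{\alpha'}$. The claim follows from~\eqref{eq:subst} by induction.

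\emph{Proof of (A3).} Extend $f$ level by level, first to $S_i$ by the hypothesis and then to the gadgets of $\mathcal A_i$ by (X4). Put $z_\alpha=z_\alpha(f)$. Equation~\eqref{eq:id} gives the representation. On the gadgets of level $i$ we have $\lip(f)\le\beta^{i+1}$, so (X2) gives $|z_\alpha|\le qr_\alpha$.

Fix a round $t$. Let $\tau_i(t)$ be the round in which the present level $i$ was built, and let $W_i$ be the total cost of $f$ on its gadgets. By (X2), $Y_t\le\sum_iW_i$. Condition on the whole rebuilding schedule. The network $N_i$ and the values of $f$ on it are determined before $\mathcal A_i$ is drawn. So (X4) gives $\E W_i\le\beta\E[X_{\tau_i(t)}+\sum_{j<i}W_j]$, and therefore
\[
\E Y_t\le(2\beta)^{L+1}\sum_i\E X_{\tau_i(t)} .
\]

Now remove the conditioning. Let $a=2B^i\ge2$. If level $i$ is built in round $\tau\ge a$, its expected lifetime is at most $\tau/(a-1)$ rounds, because this function of $\tau$ satisfies
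\[
\frac{\tau}{a-1}=1+\Big(1-\frac a{\tau+1}\Big)\frac{\tau+1}{a-1}.
\]
If $\tau<a$, the lifetime is $1$. In both cases $p_i(\tau)$ times the expected lifetime is at most $2$. Since $X_\tau$ is independent of the schedule from round $\tau$ on, $\E\sum_tX_{\tau_i(t)}\le2\E\sum_\tau X_\tau$. This proves (A3).

\emph{Implementation.} For every atom of every level, store $\ip{\tilde g}{\Theta_\alpha}$ and its accumulated coefficient in $\Xi$. Keep the live atoms that pass the threshold in a search tree. A request about an arc involves only the atoms that touch its spring in $S_0$. When level $i\ge1$ is built, we obtain the new numbers $\ip{\tilde g}{\Theta_{\alpha'}}$ from~\eqref{eq:subst}. When it is discarded, we use~\eqref{eq:subst} to pass its coefficients down to $\mathcal R_i$. Both steps take $\chi(1+|S_i|)$ work. When level $0$ is discarded, we write $\Xi$ out explicitly in $m\chi$ work.

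Level $0$ is rebuilt $O(\log n)$ times in expectation. A rebuild of level $i\ge1$ includes level $i-1$ with conditional probability at least $1/B$. So each replaced spring takes part in at most $B$ rebuilds of level $i$ in expectation.
\end{proof}

\subsection{The Barrier}

Let $2\le K\le\poly(n)$, and let $p=\Theta(\log n)$ be large enough. The \emph{slack} of an arc is $s_e(\varphi)=K(1-\varphi(e)/w_e)$. On potentials with positive slacks define
\[
\Phi(\varphi)=-\lambda\ip b\varphi+\Psi(\varphi),\qquad\Psi(\varphi)=\sum_e\psi(s_e(\varphi)),\qquad\psi(s)=-\ln s+\frac{s^{-p}}p .
\]
We always have $1/2\le\lambda\OPT\le2Km$. Let $\varphi^*$ be a minimizer of $\Phi$, with value $\Phi^*$. Put $\omega(s)=1+s^{-p}$, so that $\psi'(s)=-\omega(s)/s$.

\begin{lemma}[Properties of the barrier]\label{lem:bar}
\leavevmode
\begin{enumerate}
\item[(a)] If $\Phi(\varphi)\le\Phi^*+m$, then all slacks of $\varphi$ lie in $[1/2,2K]$.
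\item[(b)] The flow $F_e=K\omega(s_e)/(\lambda s_ew_e)$ has $b^F=b+\nabla\Phi(\varphi)/\lambda$ and
\[
w(F)-\ip{b^F}\varphi=\frac1\lambda\sum_e\omega(s_e)\le\frac{2m}\lambda+\frac{w(F)}K .
\]
\item[(c)] $\Psi(\varphi^*)\le9m$, and $\Psi\ge-m\ln(2K)$ everywhere.
\end{enumerate}
\end{lemma}
\begin{proof}
The slacks of two opposite arcs sum to $2K$. This gives the upper bound in (a) and the lower bound in (c). If $\Phi(\varphi)\le\Phi^*+m$, then
\[
s_e^{-p}/p\le\Phi(0)+m+\lambda\OPT+m\ln(2K)\le\poly(n),
\]
so $s_e\ge1/2$ by the choice of $p$.

The two identities in (b) are direct computations. The inequality follows from $\omega(s)\le2+\omega(s)/s$.

At $\varphi^*$ we have $b^F=b$, so $\lambda w(F)\le2Km+\sum_e\omega(s_e)$. By (b), $\sum_e\omega(s_e)\le8m$. Together with (a), this gives $\Psi(\varphi^*)\le9m$.
\end{proof}

\subsection{Reducing the Gap}

\begin{lemma}[Gap reduction]\label{lem:gap}
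Let $n^{-O(1)}\le\delta\le1$. Given $\bar\varphi$ with $\Phi(\bar\varphi)\le\Phi^*+\delta m$, we can w.h.p. find $\varphi$ with $\Phi(\varphi)\le\Phi^*+0.9\,\delta m$ in $(m+K)\chi$ work and $K\chi$ depth.
\end{lemma}

The rest of this subsection proves the lemma. With $q$ from Lemma~\ref{lem:dyn} and a large constant $C$, put
\[
\gamma=\frac1{Cq},\quad\zeta=\frac\gamma{Cp},\quad\kappa=\frac\gamma{Cpq\log n},\quad\eta=\frac\kappa{8qK},\quad t_{\max}=\lceil10/\eta\rceil\le K\chi .
\]

\paragraph{Springs.}
Each arc has a \emph{recorded slack} $\tilde s_e$, which is its slack when it was last refreshed. Put
\[
\omega_e=\omega(\tilde s_e),\qquad\xi_e=\sqrt{\delta/\omega_e}\le1,\qquad\sigma_e=w_e\tilde s_e/K,\qquad x_e(f)=f(e)/\sigma_e .
\]
Adding $f$ to the potential lowers the slack of $e$ by $\tilde s_ex_e(f)$. The spring of $e$ has one edge for each $a\in\{1,\frac12,\frac14,\dots\}$ with $a\ge\xi_e$, of length $a\sigma_e$ and capacity $a\omega_e/\sigma_e$. Recorded slacks will lie in $[1/2,2K]$, so a spring has $O(\log n)$ edges. On each of them, capacity times length is at least $\delta$.

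Let $f$ be a potential on this spring, with tension $\sigma_ex_a$ on edge $a$, and let $x=x_e(f)=\sum_ax_a$. Then $|x_a|\le a\lip(f)$ and $\cost_e(f)=\omega_e\sum_aa|x_a|$. Hence
\begin{equation}\label{eq:spring}
|x|\le2\lip(f),\qquad\omega_e\xi_e|x|\le\cost_e(f),\qquad\omega_ex^2\le O(\log n)\lip(f)\cost_e(f).
\end{equation}
Conversely, suppose $f$ is given on $V$ and $|x|\le1$. Put the whole tension on the edge with the least $a\ge\max(|x|,\xi_e)$. This extension has $\lip(f)\le1$ on the spring, and
\begin{equation}\label{eq:conv}
\cost_e(f)\le2\omega_e(x^2+\xi_e|x|).
\end{equation}

\paragraph{The algorithm.}
Start from $\varphi_1=\bar\varphi$, with all arcs refreshed. Let $\bar s_e=s_e(\bar\varphi)$. We run the structure of Lemma~\ref{lem:dyn} with
\[
\ip{\tilde g}f=\lambda\ip bf-\sum_e\omega_ex_e(f),
\]
which is the negative gradient of $\Phi$ computed from the recorded slacks. (Routing $b$ on a spanning tree writes $\ip bf$ in terms of tensions.) Round $t$ is as follows.
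\begin{enumerate}
\item For each live atom with $|\ip{\tilde g}{\Theta_\alpha}|\ge\gamma c_\alpha$, put $y_\alpha=\kappa\sgn\ip{\tilde g}{\Theta_\alpha}\cdot\max(r_\alpha,\delta/c_\alpha)$. Let $\Delta_t=\sum_\alpha y_\alpha\Theta_\alpha$, summed over these atoms.
\item Put $\varphi_{t+1}=\varphi_t+\Delta_t+2\eta(\bar\varphi-\varphi_t)$.
\item Let $\Lambda=C\log n$. For each atom of step 1, draw $\lceil\Lambda c_\alpha|y_\alpha|/(\zeta\delta)\rceil$ arcs by (A2). Draw $\lceil(\Lambda/\zeta)\sum_e\nu_e\rceil$ more arcs with probabilities proportional to
\[
\nu_e=2\eta\Big(1+\frac{|\bar s_e-\tilde s_e|}{\xi_e\tilde s_e}\Big).
\]
Refresh all drawn arcs: record their slacks at $\varphi_{t+1}$, replace their springs, and update $\tilde g$ and $\nu$.
\end{enumerate}
The output is $\varphi_t$ for a uniformly random $t\le t_{\max}$. We store the iterate as $\varphi_t=\bar\varphi+(1-2\eta)^t\,\Xi$, so step 2 touches only the atoms of step 1. The numbers $\nu_e$ are kept in a tree of partial sums.

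\paragraph{The invariant.}
We maintain, at the start of every round,
\begin{equation}\label{eq:inv}
|s_e(\varphi_t)-\tilde s_e|\le\zeta\xi_e\tilde s_e\qquad\text{for all }e .
\end{equation}
Call $|x_e(\varphi_{t+1}-\varphi_t)|/(\zeta\xi_e)$ the \emph{movement} of $e$ in round $t$. By~\eqref{eq:spring} and $\omega_e\xi_e^2=\delta$, we have $|x_e(\Delta_t)|/\xi_e\le\sum_\alpha|y_\alpha|\cost_e(\Theta_\alpha)/\delta$. By~\eqref{eq:inv}, $2\eta|x_e(\bar\varphi-\varphi_t)|/\xi_e\le\nu_e$. So, given the past, an arc with movement $\mu$ escapes step 3 with probability at most $e^{-\Lambda\mu}$. The probability that, from a given round on, it accumulates movement more than $1$ without being refreshed is therefore at most $e^{-\Lambda}$. W.h.p. this never happens. The ideal process refreshes such an arc anyway, and then~\eqref{eq:inv} always holds.

\paragraph{Local estimates.}
Let $g=-\nabla\Phi(\varphi_t)$, $\Phi_t=\Phi(\varphi_t)$ and $\bar\Phi=\Phi(\bar\varphi)$. If $|s/\tilde s_e-1|\le1/(4p)$, then $\psi''(s)\le3p\,\omega_e/\tilde s_e^2$. With~\eqref{eq:inv} this gives
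\begin{align}
|\ip{g-\tilde g}f|&\le3p\zeta\sum_e\omega_e\xi_e|x_e(f)|,\label{eq:E1}\\
\Phi(\varphi_t+f)&\le\Phi_t-\ip gf+\tfrac32p\sum_e\omega_ex_e(f)^2\qquad\text{if all }|x_e(f)|\le\tfrac1{8p}.\label{eq:E2}
\end{align}

Let $h(x)=\min(x^2,|x|)$. Since $((1+x)^{-p}-1)/p\ge-\ln(1+x)$, we have
\[
\psi(s(1+x))-\psi(s)-\psi'(s)sx\ge\omega(s)\big(x-\ln(1+x)\big)\ge\omega(s)h(x)/4 .
\]
Using~\eqref{eq:inv} again, every $\varphi'$ with positive slacks satisfies
\begin{equation}\label{eq:E3}
D_t(\varphi'):=\Phi(\varphi')-\Phi_t+\ip g{\varphi'-\varphi_t}\ \ge\ \tfrac18\sum_e\omega_eh\big(x_e(\varphi'-\varphi_t)\big).
\end{equation}
Write $\bar D_t=D_t(\bar\varphi)$ and $D^*_t=D_t(\varphi^*)$. If $f$ is the difference of two potentials with positive slacks, then $x=x_e(f)$ has $|x|\le4K$, and so
\begin{equation}\label{eq:h}
x^2\le4Kh(x),\qquad\omega_e\xi_e|x|\le\omega_eh(x)+\delta .
\end{equation}

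Let $C_t=\sum_\alpha c_\alpha|y_\alpha|$ and $\mathcal G_t=\ip{\tilde g}{\Delta_t}$. By step 1, $\mathcal G_t\ge\gamma C_t$.

\begin{claim}[Descent]\label{cl:desc}
$\Phi_t-\Phi_{t+1}\ge\frac12\mathcal G_t+2\eta(\Phi_t-\bar\Phi)+\frac74\eta\bar D_t$.
\end{claim}
\begin{proof}
By (A2), $\cost(\Delta_t)\le C_t$. By (A1), the atoms with $|y_\alpha|=\kappa r_\alpha$ contribute at most $q\kappa$ to $\lip(\Delta_t)$. Every other moved atom has $\cost(y_\alpha\Theta_\alpha)\le\kappa\delta$. Since capacity times length is at least $\delta$, it has $\lip(y_\alpha\Theta_\alpha)\le\kappa$, and at most $q$ atoms touch any spring. So $\lip(\Delta_t)\le2q\kappa$, and~\eqref{eq:spring} gives
\[
|x_e(\Delta_t)|\le4q\kappa,\qquad\sum_e\omega_e\xi_e|x_e(\Delta_t)|\le C_t,\qquad\sum_e\omega_ex_e(\Delta_t)^2\le O(q\kappa\log n)C_t .
\]

Now let $f=2\eta(\bar\varphi-\varphi_t)$. Then $|x_e(f)|\le8\eta K$ and $\ip gf=2\eta(\Phi_t-\bar\Phi+\bar D_t)$. By~\eqref{eq:E3} and~\eqref{eq:h}, $\sum_e\omega_ex_e(f)^2\le128\eta^2K\bar D_t$. Apply~\eqref{eq:E2} to $\Delta_t+f$ and~\eqref{eq:E1} to $\Delta_t$:
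\[
\Phi_t-\Phi_{t+1}\ge\mathcal G_t-O(p\zeta+pq\kappa\log n)C_t+2\eta(\Phi_t-\bar\Phi+\bar D_t)-O(p\eta^2K)\bar D_t .
\]
For large $C$, the two error terms are at most $\gamma C_t/2\le\mathcal G_t/2$ and $\eta\bar D_t/4$.
\end{proof}

The claim gives $\Phi_{t+1}-\bar\Phi\le(1-2\eta)(\Phi_t-\bar\Phi)$. By induction $\Phi_t\le\bar\Phi$ for all $t$, so Lemma~\ref{lem:bar}(a) keeps all slacks in $[1/2,2K]$, as we assumed.

\begin{claim}[Work]\label{cl:work}
The algorithm has depth $K\chi$ and expected work $(m+K)\chi$.
\end{claim}
\begin{proof}
Sum Claim~\ref{cl:desc} over all rounds. Since $\bar\Phi-\Phi_t\le\delta m$ and $\eta t_{\max}=O(1)$, we get $\sum_t(\mathcal G_t+\eta\bar D_t)=O(\delta m)$. Thus $\sum_tC_t=O(\delta m/\gamma)$. Each moved atom contributes at least $\kappa\delta$ to $C_t$, so atoms are moved $O(m/(\gamma\kappa))\le m\chi$ times in all.

By~\eqref{eq:inv}, \eqref{eq:h} and~\eqref{eq:E3},
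\[
\sum_e\nu_e\le2\eta\sum_e\big(2+|x_e(\bar\varphi-\varphi_t)|/\xi_e\big)\le2\eta(3m+8\bar D_t/\delta),
\]
and this sums to $O(m)$ over all rounds. So step 3 draws at most $m\chi+t_{\max}$ arcs in all. The total movement, which bounds the extra refreshes of the ideal process, is also at most $m\chi$. Now apply Lemma~\ref{lem:dyn}.
\end{proof}

\begin{claim}[Progress]\label{cl:prog}
The output $\varphi$ satisfies $\E\Phi(\varphi)\le\Phi^*+0.6\,\delta m$.
\end{claim}
\begin{proof}
The potential $\Delta^*=\varphi^*-\bar\varphi$ is fixed before the algorithm starts. Put $Z_t=D^*_t+\bar D_t+\delta m$. Since $h(x-x')\le4h(x)+4h(x')$, inequality~\eqref{eq:E3} gives $\sum_e\omega_eh(x_e(\Delta^*))\le32(D^*_t+\bar D_t)$. By~\eqref{eq:h},
\begin{equation}\label{eq:wit}
\sum_e\omega_e\xi_e|x_e(\Delta^*)|\le32Z_t,\qquad\sum_e\omega_ex_e(\Delta^*)^2\le128KZ_t .
\end{equation}
The potential $f=\Delta^*/(4K)$ has $|x_e(f)|\le1$ in every round. By~\eqref{eq:conv}, it satisfies the hypothesis of (A3) with $X_t=32Z_t/K$.

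Write $f=\sum_\alpha z_\alpha\Theta_\alpha$ as in (A3). A moved atom has $|z_\alpha|\le q|y_\alpha|/\kappa$, and any other atom has $|\ip{\tilde g}{\Theta_\alpha}|<\gamma c_\alpha$. So $\ip{\tilde g}f\le(q/\kappa)\mathcal G_t+\gamma Y_t$. By the choice of $\eta$, this says
\[
\tfrac12\mathcal G_t\ge\eta\big(\ip{\tilde g}{\Delta^*}-4K\gamma Y_t\big).
\]
By~\eqref{eq:E1} and~\eqref{eq:wit}, $\ip{\tilde g}{\Delta^*}\ge\ip g{\Delta^*}-96p\zeta Z_t$. By the definition of $D_t$, we have $\ip g{\Delta^*}=\bar\Phi-\Phi^*+D^*_t-\bar D_t$. Substituting into Claim~\ref{cl:desc},
\[
\frac{\Phi_t-\Phi_{t+1}}\eta\ge2(\Phi_t-\Phi^*)-(\bar\Phi-\Phi^*)+D^*_t+\tfrac34\bar D_t-96p\zeta Z_t-4K\gamma Y_t .
\]

Sum over $t$ and take expectations. By (A3), the last two terms amount to at most
\[
(96p\zeta+128q\gamma)\E\sum_tZ_t\le\tfrac1{10}\E\sum_tZ_t .
\]
Also $D^*_t+\frac34\bar D_t-Z_t/10\ge-\delta m/10$. Hence
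\[
\frac{\delta m}\eta\ge\sum_t\big(2\E[\Phi_t-\Phi^*]-1.1\,\delta m\big).
\]
Since $\eta t_{\max}\ge10$, the average of $\E[\Phi_t-\Phi^*]$ over $t$ is at most $0.6\,\delta m$.
\end{proof}

By Markov's inequality, the output has gap at most $0.9\,\delta m$ with probability at least $1/3$. Abort a run that exceeds ten times the work bound of Claim~\ref{cl:work}. Perform $O(\log n)$ independent runs in parallel and keep the best output. This proves Lemma~\ref{lem:gap}. \qed

\subsection{Uncapacitated Minimum Cost Flow Algorithm}

\begin{lemma}[Acyclic approximate flow]\label{lem:flow}
Let $\eps\ge n^{-O(1)}$ and let $c$ be a constant. In $(m+1/\eps)\chi$ work and $\chi/\eps$ depth we can w.h.p. find a feasible potential $\varphi$ and a flow $F$, supported on arcs with $\varphi(e)>0$, such that
\[
\|b^F-b\|_1\le n^{-c},\qquad w(F)-\ip{b^F}\varphi\le\eps\OPT .
\]
\end{lemma}
\begin{proof}
Take $K=\lceil C/\eps\rceil$. Use Theorem~\ref{thm:const} to find $U\in[\OPT,2\OPT]$. Start with $\lambda=1/U$ and $\varphi=0$. By symmetry and convexity, $0$ minimizes $\Psi$, so the gap $\Phi(0)-\Phi^*$ is at most $1\le m/2$.

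Suppose the gap is at most $m/2$, and multiply $\lambda$ by $1+\vartheta$. The new function is $(1+\vartheta)\Phi-\vartheta\Psi$. By Lemma~\ref{lem:bar}(c), the new gap is at most $(1+\vartheta)m/2+\vartheta(9m+m\ln(2K))$. This is at most $m$ for a suitable $\vartheta=\Theta(1/\log n)$. A constant number of calls to Lemma~\ref{lem:gap} restore the bound $m/2$. After $O(\log^2n)$ such stages we reach $\lambda=2Km/U$, so that $\lambda\OPT\ge Km$.

With $O(\log n)$ further calls, we make the gap smaller than any prescribed inverse polynomial. Slacks lie in $[1/2,2K]$, so within distance $n^{-O(1)}$ of the current point the second derivatives of $\Phi$ are $n^{O(1)}$. The exponents here do not depend on the prescribed polynomial. Hence we can make $\|\nabla\Phi(\varphi)\|_1/\lambda$ smaller than any inverse polynomial as well.

Take the flow of Lemma~\ref{lem:bar}(b). It has $w(F)-\ip{b^F}\varphi\le(2\OPT+w(F))/K$. Since $\ip{b^F}\varphi\le2\OPT$, we get $w(F)=O(\OPT)$, and the difference is at most $\eps\OPT$ for large $C$. Finally, cancel the flow on opposite arcs, which only lowers the cost. Since $\omega(s)/s$ is decreasing, the remaining flow is on the arc of smaller slack, and that arc has $\varphi(e)>0$.
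\end{proof}

\begin{theorem}[Parallel uncapacitated minimum cost flow]\label{thm:flow}
Given integer demands $b$ bounded by $\poly(n)$ and $\eps\in(0,1/2)$, we can w.h.p. compute a flow $F$ with $b^F=b$ and a feasible potential $\varphi$ with $w(F)\le(1+\eps)\ip b\varphi$, in $mn^{o(1)}$ work and $\eps^{-1}n^{o(1)}$ depth.
\end{theorem}
\begin{proof}
If $\eps\ge1/m$, apply Lemma~\ref{lem:flow} with accuracy $\eps/4$ and large $c$, and route $b-b^F$ on a spanning tree. Since $\OPT\ge1$, the correction changes the cost and the dual value by a negligible amount. The work is $m\chi$ and the depth is $\chi/\eps$.

If $\eps<1/m$, the depth bound allows us to run the sequential algorithm of~\cite{CKL22}, which finds an optimal flow and optimal potentials in $m^{1+o(1)}$ time.
\end{proof}

\section{Parallel Approximate Shortest Paths}

\begin{theorem}[Parallel approximate shortest paths]\label{thm:sssp}
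Given a source $s$ and $\eps\in(0,1/2)$, we can w.h.p. compute a spanning tree $\mathcal T$ with $\dist_{\mathcal T}(s,v)\le(1+\eps)\dist(s,v)$ for all $v$, in $m\chi$ work and $\chi/\eps$ depth.
\end{theorem}
\begin{proof}
If $\eps<1/m$, run Dijkstra's algorithm. Otherwise write $d(v)=\dist(s,v)$, and find $\tilde d(v)\in[d(v),2d(v)]$ by Theorem~\ref{thm:const}. Let $M=n\max_v\tilde d(v)$. We keep a set $U$ of unfinished vertices, initially $V\setminus\{s\}$, and repeat the following while $U$ is nonempty.

Put $b_v=\lceil M/\tilde d(v)\rceil$ for $v\in U$, and $b_v=1$ for the other vertices $v\ne s$. Choose $b_s$ so that the demands sum to zero. Then $\OPT=\sum_{v\ne s}b_vd(v)\le3M|U|$. Apply Lemma~\ref{lem:flow} with accuracy $\eps/48$, and shift $\varphi$ so that $\varphi(s)=0$. The flow is acyclic, and every $v\ne s$ has net inflow $b^F_v\ge b_v/2>0$. Let each $v\ne s$ independently choose an incoming arc with probability proportional to its flow. The chosen arcs form a tree $\mathcal T$ rooted at $s$, and no flow enters $s$.

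Let $\bar d(v)=\E\dist_{\mathcal T}(s,v)$. By acyclicity, the choice at $v$ is independent of the tree distances of its in-neighbors. So
\[
\bar d(v)\sum_{e=(v',v)}F_e=\sum_{e=(v',v)}F_e\big(\bar d(v')+w_e\big).
\]
Summing over $v$ gives $\sum_vb^F_v\bar d(v)=w(F)$. Therefore
\[
\E\sum_{v\ne s}b^F_v\big(\dist_{\mathcal T}(s,v)-\varphi(v)\big)\le\frac\eps{48}\OPT\le\frac{\eps M|U|}{16}.
\]
All terms are nonnegative, because $\varphi(v)\le d(v)$.

Remove $v$ from $U$ if $\dist_{\mathcal T}(s,v)\le(1+\eps)\varphi(v)$. A vertex that stays has $\dist_{\mathcal T}(s,v)-\varphi(v)\ge\eps d(v)/2$, so it contributes at least $\eps M/8$ to the sum. Hence $|U|$ halves in expectation, and w.h.p. $U$ is empty after $O(\log n)$ repetitions.

Let $D(v)$ be the least distance from $s$ to $v$ in any of these trees, so $D(v)\le(1+\eps)d(v)$. Give each $v\ne s$ its parent $v'$ in a tree that attains $D(v)$. Then $D(v')+w_{v'v}\le D(v)$. These parents therefore form a spanning tree in which every $v$ is within distance $D(v)$ of $s$.
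\end{proof}

\end{document}
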